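# Strange duality for orthogonal bundles on the projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal M$ be the stack of slope-semistable $SO(r)$-bundles on the complex projective plane with $c_2=2k$, and let $\mathcal N_d$ be Sorger's stack of semistable theta characteristics of plane curves of degree $d$. They carry Pfaffian line bundles $\mathcal D$ and $\mathcal P$. The Pfaffian of the cohomology of a tensor product defines a linear map $H^0(\mathcal N_d,\mathcal P^r(k))^*\to H^0(\mathcal M,\mathcal D^d)$. We prove that it is an isomorphism for all $r\ge 9$, $k\ge1$ and $d\ge1$. We also compute these spaces as representations of $SL(3)$ for $d\le3$.

## 1. Introduction

The purpose of this article is to establish a strange duality on a surface for the orthogonal groups.

On curves, strange duality is known for the linear groups [Be1, MO1] and the symplectic groups [A1, Be2]. The question of other structure groups is raised in [MO2, §2.4]. For spin groups, the Pfaffians attached to theta characteristics describe the theta functions of level one [Be2], but the naive duality fails in general [MW].

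On the plane $\mathbb P_2$, Le Potier's conjecture pairs sheaves of rank $r$, with $c_1=0$ and $c_2=n$, with one-dimensional sheaves of degree $d$. After the cases treated by Danila [Da], Abe [A2] and Göttsche–Yuan [GY], Yuan [Y] proved it for $d\le3$ and for $n\in\{r,r+1\}$, and obtained injectivity on one side in general. These results concern the linear groups. We know of no earlier formulation or result for the following problem.

**Problem.** *Find a strange dual for the spaces of generalized theta functions on the moduli of orthogonal bundles on $\mathbb P_2$.*

Let $\mathcal M$ be the stack of $SO(r)$-bundles whose underlying vector bundle $E$ is slope-semistable with $c_2(E)=2k$. The parity of $c_2$ means that $E$ lifts to $\mathrm{Spin}(r)$. Let $\mathcal D$ be the Pfaffian square root of the Donaldson determinant bundle. Let $\mathcal N_d$ be the stack of semistable theta characteristics $G$ of degree $d$. It carries a Pfaffian bundle $\mathcal P$, and a bundle $\mathcal O(1)$ coming from the linear system of curves. The Pfaffian of the cohomology of $E\otimes G$ gives a linear map
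$$\mathrm{SD}_d:H^0(\mathcal N_d,\mathcal P^r(k))^*\longrightarrow H^0(\mathcal M,\mathcal D^d).$$

**Theorem 1.1.** *For $r\ge9$, $k\ge1$ and $d\ge1$, the map $\mathrm{SD}_d$ is an isomorphism. In particular, $H^0(\mathcal M,\mathcal D^d)$ is spanned by the Pfaffians attached to theta characteristics of smooth plane curves of degree $d$.*

All components of $\mathcal N_d$ enter the statement, including, for odd $d$, that of the sheaves $\mathcal O_C((d-3)/2)$. We do not treat $r\le8$ or odd $c_2$.

Section 2 constructs $\mathrm{SD}_d$. In Section 3 we show that the canonical class of $\mathcal N_d$ is $8\mathcal P-\frac32(d+1)\mathcal O(1)$, which is the source of the bound on $r$.

In Section 4 we extend sections from the loci where the theta characteristic of one of two given lines splits off. These loci are log canonical centres of an explicit boundary. Section 5 proves the injectivity of $\mathrm{SD}_d$ by invariant theory, and Section 6 deduces surjectivity. In Section 7 we obtain the following formulas, where $S_d=H^0(\mathbb P_2,\mathcal O(d))$ and negative symmetric powers are zero.

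**Proposition 1.2.** *Let $r\ge9$ and $k\ge1$. As $SL(3)$-modules, $H^0(\mathcal M,\mathcal D^d)=\mathrm{Sym}^kS_d$ for $d=1,2$, and*
$$H^0(\mathcal M,\mathcal D^3)=\mathrm{Sym}^kS_3\oplus\mathrm{Sym}^{k-2}S_3\oplus\mathrm{Sym}^{k-4}S_3\oplus\mathrm{Sym}^{k-r/2}S_3,$$
*the last summand being omitted for odd $r$.*

## 2. The strange duality morphism

We work over $\mathbb C$, with coordinates $x,y,z$ on $\mathbb P_2$. Put $\ell=\{z=0\}$ and $\ell'=\{y=0\}$.

### 2.1 Theta characteristics and Pfaffian bundles

A *theta characteristic* is a pure one-dimensional sheaf $G$ with a symmetric isomorphism $G\to G^D=\mathcal Ext^1(G,\mathcal O(-3))$. It has $\chi(G)=0$. Its degree is that of its Fitting support. It is semistable if all its subsheaves have $\chi\le0$.

By Sorger [S1, S3], the stack $\mathcal N_d$ is the quotient of a scheme $\Omega$ by a general linear group, and there is a good quotient $\Omega\to N_d$ which is normal and projective. The points of $N_d$ are the polystable theta characteristics. The form on a given sheaf is unique up to automorphism. We let $\mathcal N_0$ be a point.

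Every flat family of theta characteristics, semistable or not, has a Pfaffian line bundle $\mathrm{Pf}(G)$ with a section $\mathrm{pf}$ ([S2], [LS, §7]). Their squares are $\det R\Gamma(G)^{-1}$ and its canonical section. They commute with base change and are multiplicative for orthogonal sums. One has $\mathrm{Pf}(G_1\oplus G_1^D)=\det R\Gamma(G_1)^{-1}$. The parity of $h^0(G)$ is locally constant, and $-1$ acts on $\mathrm{Pf}(G)$ by $(-1)^{h^0(G)}$.

Let $\mathcal P$ be the Pfaffian bundle on $\mathcal N_d$. Let $\mathcal O(1)$, of class $h$, be the pull-back of the hyperplane bundle by the support map $\mathcal N_d\to|\mathcal O(d)|$. If $F$ is a bundle of rank $\rho$ with $c_1(F)=0$, then (see [Da, §4])
$$\det R\Gamma(F\otimes G)^{-1}\simeq\mathcal P^{2\rho}(c_2(F)).\tag{1}$$
Both $\mathcal P^2$ and $\mathcal O(1)$ descend to $N_d$. We write $\mathcal L=\mathcal P^r(k)$.

A nonzero linear form $\lambda$ defines the theta characteristic $\kappa_\lambda=\operatorname{coker}(\lambda:\mathcal O(-2)\to\mathcal O(-1))$, and a morphism
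$$\iota_\lambda:\mathcal N_d\to\mathcal N_{d+1},\qquad G\mapsto G\oplus\kappa_\lambda .$$
The sheaf $\kappa_\lambda$ has no cohomology, and $\iota_\lambda$ multiplies the equation of the support by $\lambda$. This gives canonical isomorphisms $\iota_\lambda^*\mathcal L\simeq\mathcal L$, compatible with $\iota_y\iota_z\simeq\iota_z\iota_y$.

### 2.2 Orthogonal bundles

For $E\in\mathcal M$, semistability gives $H^2(\operatorname{ad}E)=H^2(\operatorname{ad}E(-1))=0$. Thus $\mathcal M$ is smooth, and restriction to $\ell$ is a smooth morphism. Since $w_2^2\equiv c_2\pmod 2$, the bundle $E|_\ell$ is topologically trivial. Hence the open substack $\mathcal M_\ell$ of bundles trivial on $\ell$ is dense. We put $\mathcal D=\mathrm{Pf}(E\otimes\kappa_z)$. Its Pfaffian section trivializes it on $\mathcal M_\ell$.

We have $\mathcal M_\ell=[M^{\rm fr}/SO(r)]$, where $M^{\rm fr}$ is the moduli space of bundles framed along $\ell$. We recall its ADHM description [Do]. Let $H$ be a symplectic space of dimension $n=2k$. Consider the triples $(X,Y,I)$, where $X,Y$ are self-adjoint endomorphisms of $H$ and $I:\mathbb C^r\to H$, such that
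$$[X,Y]+II^*=0.\tag{2}$$
Choy [C, Cor. 1.2] proves that, for $r\ge5$, the quotient of the scheme (2) by $Sp(H)$ is an irreducible normal variety with smooth locus $M^{\rm fr}$. The two therefore have the same ring of functions. This ring is a positively graded domain, so $\mathcal M$ is irreducible, and the units on $M^{\rm fr}$ and on $\mathcal M$ are constant.

The cohomology of $E$ is read from the triple:

- $R\Gamma(E(-2))$ and $R\Gamma(E(-1))$ both equal $H[-1]$, and $x,y,z$ act between them as $X,Y,1$.
- $R\Gamma(E)=[\mathbb C^r\xrightarrow{I}H]$ in degrees $0,1$, and $z:R\Gamma(E(-1))\to R\Gamma(E)$ is the inclusion.
- $R\Gamma(E(-3))=[H\xrightarrow{I^*}\mathbb C^r]$ in degrees $1,2$, and $z:R\Gamma(E(-3))\to R\Gamma(E(-2))$ is the projection.

Likewise, any vector bundle $F$ of rank $\rho$ trivial on $\ell$ gives endomorphisms $X_F,Y_F$ of $H^1(F(-1))$ with $\operatorname{rank}[X_F,Y_F]\le\rho$.

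### 2.3 Construction of the morphism

**Theorem 2.1.** *(i) On $\mathcal M\times\mathcal N_d$ there is an isomorphism $\mathrm{Pf}(E\otimes G)\simeq\mathcal D^d\boxtimes\mathcal L$. Let $\theta_d$ be the section corresponding to $\mathrm{pf}$.*

*(ii) Put $\delta_\lambda=\theta_1(\,\cdot\,,\kappa_\lambda)$. The isomorphisms can be chosen so that*
$$\theta_{d+1}(E,G\oplus\kappa_\lambda)=\delta_\lambda(E)\,\theta_d(E,G).$$

**Proof.** (i) Expand the two universal classes in a basis of $K(\mathbb P_2)$. This shows that $\det R\Gamma(E\otimes G)^{-1}$ is an external product (compare [Da, §2.3]). By (1) and the equality $[G]=d[\kappa_z]$, it is $\mathcal D^{2d}\boxtimes\mathcal L^2$. So the two sides of (i) differ by a line bundle coming from a $\mu_2$-torsor. By the Künneth formula, this difference is a product $\eta_1\boxtimes\eta_2$ over each component of $\mathcal N_d$.

Take $E=F\oplus F^*\oplus\mathcal O^{r-4}$, with $F$ of rank two, trivial on $\ell$, and $c_2(F)=k$. Formula (1) shows that $\eta_2$ is trivial.

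The class of $\eta_1=\mathrm{Pf}(\,\cdot\otimes G)\otimes\mathcal D^{-d}$ does not change when $\kappa_z$ is added to $G$. By the same torsor argument it is constant in connected families of theta characteristics, semistable or not. Corollary 3.4 below, whose proof is independent of this theorem, reduces us to $G=\kappa_z$ or $G=\mathcal O_C$ with $C$ a cubic. The first case is the definition of $\mathcal D$. In the second, $\mathcal O_C$ deforms to $\mathcal O_{3\ell}$, and then to the associated graded $\kappa_z\oplus\mathcal O_\ell\oplus\mathcal O_\ell^D$. Since $\det E$ is trivial, $\det R\Gamma(E|_\ell)^{-1}\simeq\mathcal D^2$, and $\eta_1$ is trivial.

(ii) The two sides differ by a unit on $\mathcal M\times\mathcal N_d\times(S_1\setminus0)$, that is, by one constant for each component of $\mathcal N_d$. Each such component maps into a single component of $\mathcal N_{d+1}$. The graph so formed has no cycles, so the constants can be removed by rescaling. $\square$

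Put $R_d=H^0(\mathcal N_d,\mathcal L)^*$. The section $\theta_d$ defines $\mathrm{SD}_d:R_d\to H^0(\mathcal M,\mathcal D^d)$. Since $\mathcal N_d$ is smooth (Proposition 3.1), $R_d$ is spanned by evaluations at general points. The image of $\mathrm{SD}_d$ is thus spanned by the corresponding sections $\theta_d(\,\cdot\,,G)$.

The transposes of $\iota_z^*$ and $\iota_y^*$ are commuting operators of degree one on $R=\bigoplus_{d\ge0}R_d$. We also denote them by $\delta_z$ and $\delta_y$. By (ii), $\mathrm{SD}=\bigoplus\mathrm{SD}_d$ is $\mathbb C[\delta_z,\delta_y]$-linear.

## 3. Preliminaries: the canonical sheaf and the local structure of $\mathcal N_d$

### 3.1 The canonical sheaf

**Proposition 3.1.** *(i) The stack $\mathcal N_d$ is smooth of dimension $d(d+3)/2$.*

*(ii) For $d\ge3$, the locus where the sheaf $G$ is not stable has codimension at least two in $\mathcal N_d$ and in $N_d$.*

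*(iii) The canonical class of $\mathcal N_d$ is $\mathbb Q$-linearly equivalent to $8\mathcal P-\frac32(d+1)h$. For $d\ge3$ the same holds on $N_d$.*

**Proof.** (i) The tangent complex is the summand $R\Gamma(\mathrm{Sym}^2(G)(3))$ of
$$R\mathrm{Hom}(G,G)[1]=R\Gamma(G\otimes^LG(3)),$$
where the symmetric square is derived. By Serre duality, $\mathrm{Ext}^2$ vanishes between any two semistable sheaves with $\chi=0$. This gives smoothness, and Riemann–Roch gives the dimension.

(ii) A non-stable $G$ contains a stable subsheaf $G_1$ with $\chi=0$ and degree $d_1<d$. The form on $G_1$ is nondegenerate or zero. In the first case $G$ is an orthogonal sum, and by (i) such sums have codimension at least $d_1(d-d_1)\ge2$.

In the second case put $G_0=G_1^\perp/G_1$. The stack of pairs $G_1\subset G$ is smooth, by the same vanishing of $\mathrm{Ext}^2$. Its tangent complex is obtained from that of $\mathcal N_d$ by removing the graded pieces $R\Gamma(G_0\otimes^LG_1^D(3))$ and $R\Gamma(\mathrm{Sym}^2(G_1^D)(3))$. So its image has codimension at least $d_1(d-2d_1)+d_1(d_1+3)/2\ge2$.

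A prime divisor of $N_d$ is generically Cartier, so its inverse image contains a divisor. As the stable locus is saturated, the assertion for $N_d$ follows.

(iii) We apply Grothendieck–Riemann–Roch, as is done in [Da, §3.1] for sheaves without a form. Let $t$ be the class of a line, and $\mathrm{pr}$ the projection to $\mathcal N_d$. Self-duality gives
$$\mathrm{ch}\,G=e^{-3t/2}(g_1+g_3+\cdots),\qquad g_1=d\,t+h,$$
with terms $g_i$ of odd degree only. Since $e^{-3t/2}\,\mathrm{td}(\mathbb P_2)=1-t^2/8$, we get $-2\mathcal P=\mathrm{pr}_*g_3-h/8$. Moreover
$$\mathrm{ch}(\mathrm{Sym}^2(G)(3))=g_1+\tfrac12g_1^2+4g_3+\cdots.$$
The first Chern class of the tangent complex is therefore
$$\mathrm{pr}_*\big(4g_3+\tfrac34tg_1^2+t^2g_1\big)=-8\mathcal P+\tfrac32(d+1)h.$$
Over the stable locus, $\mathcal N_d\to N_d$ is a $\mu_2$-gerbe. The statement for $N_d$ then follows from (ii). $\square$

**Lemma 3.2.** *(i) The class $\mathcal P+ah$ is ample on $N_d$ for $a\gg0$.*

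*(ii) For every $G\in\mathcal N_d$ there is a nonzero vector bundle $F$, trivial on $\ell$, with $H^*(F\otimes G)=0$.*

**Proof.** Take $b\gg a\gg0$ and consider maps $\gamma:\mathcal O(a)^u\to\mathcal O(b)^v$ with $ua=vb$. By [AK, §7], the determinants of $H^0(\gamma\otimes G)$ are sections of ample line bundles on the moduli space of semistable sheaves, and they have no common zero. The space $N_d$ maps injectively, hence finitely, to this moduli space. Now (i) follows from (1), since $u>v$ and $h$ is nef.

For (ii), we may assume $u-v\ge2$ and $\gamma$ general. Then $\gamma$ is surjective, and $F=\ker\gamma$ satisfies $H^*(F\otimes G)=0$. Since $H^1(\ell,F^*(a))=0$, the deformations of $\gamma$ induce all deformations of $F|_\ell$. Thus $F|_\ell$ is rigid of degree zero, hence trivial. $\square$

### 3.2 Restriction to two lines

Let $\mathfrak B_d$ be the space of *nets* $B=xB_1+yB_2+zB_3$, where the $B_i$ are symmetric $d\times d$ matrices. Put $Q=\ell\cup\ell'$.

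**Lemma 3.3.** *There is a smooth scheme $T$, with a smooth surjection $T\to\mathcal N_d$ and a smooth morphism $T\to\mathfrak B_d$, such that on $Q\times T$*
$$G\otimes^L\mathcal O_Q\simeq[\mathcal O_Q(-2)^d\xrightarrow{B}\mathcal O_Q(-1)^d].$$
*In particular, locally on $T$, the equation of the support of $G$ agrees with $\det B$ modulo $yz$, up to a unit of $T$.*

**Proof.** We first find $B$ for a single $G$. Put $M=G\otimes^L\mathcal O_Q$, and let $M_\ell$ be its derived restriction to $\ell$. By semistability, the line bundle quotients of $\mathcal H^0(M_\ell)$ have degree at least $-1$. By self-duality, $\mathcal H^{-1}(M_\ell)$ is a sum of line bundles of degree at most $-2$. So $M_\ell$ and $M_\ell(1)$ have cohomology only in degree zero, of dimension $d$. Beilinson's resolution on $\ell$ shows that the cone of
$$H^0(M_\ell(1))\otimes\mathcal O_\ell(-1)\to M_\ell$$
is $\mathcal O_\ell(-2)^d[1]$. The same holds on $\ell'$.

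The space $V=H^0(M(1))$ has dimension $2d$. Since $\omega_Q=\mathcal O_Q(-1)$, it carries a nondegenerate form. It surjects onto $H^0(M_\ell(1))$ and onto $H^0(M_{\ell'}(1))$. The two kernels are orthogonal because $yz=0$ on $Q$, so they can be written $U$ and $U^\perp$.

Choose a Lagrangian $W$ complementary to $U$. To construct one, write $U=U_0\oplus\mathrm{rad}\,U$ and $U^\perp=U_0'\oplus\mathrm{rad}\,U$. Take the graph of an anti-isometry $U_0\to U_0'$, and add a Lagrangian complement of $\mathrm{rad}\,U$ in $(U_0\oplus U_0')^\perp$. Then $W$ is also complementary to $U^\perp$.

The cone of $W\otimes\mathcal O_Q(-1)\to M$ restricts to $\mathcal O(-2)^d[1]$ on both lines. Hence
$$M\simeq[W'\otimes\mathcal O_Q(-2)\xrightarrow{\psi}W\otimes\mathcal O_Q(-1)].$$
The obstruction to representing the self-duality of $M$ by a chain map lies in $W^*\otimes W^*\otimes H^1(\mathcal O_Q(-1))$. It is the restriction of the form of $V$ to $W$, so it vanishes. There are no homotopies, so the chain map is symmetric. Its component $\beta:W\to W'^*$ is invertible, as one sees on $\ell$. We take $B=\beta\psi$.

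From this presentation we get $\mathrm{Ext}^{<0}(M,M)=\mathrm{Ext}^2(M,M)=0$. Since $H^1(\mathcal O_Q)=0$, linear matrices surject onto $\mathrm{Ext}^1(M,M)$. Thus the stack $\mathcal C$ of symmetric perfect complexes on $Q$ is algebraic [L] and smooth near $M$, and $\mathfrak B_d\to\mathcal C$ is smooth.

The cokernel of $\mathrm{Ext}^1(G,G)\to\mathrm{Ext}^1(M,M)$ embeds in $\mathrm{Ext}^2(G,G(-2))=\mathrm{Hom}(G,G(-1))^*=0$. Taking invariants under the duality, we see that $\mathcal N_d\to\mathcal C$ is smooth too. We take for $T$ an atlas of $\mathcal N_d\times_{\mathcal C}\mathfrak B_d$. $\square$

**Corollary 3.4.** *The general point of each component of $\mathcal N_d$ is a line bundle on a general curve. For even $d\ge4$ there are exactly two components, distinguished by parity.*

**Proof.** Symmetric matrices of corank at least two have codimension three. By the lemma, the condition $\dim G\otimes\mathbb C(p)\ge2$ has codimension at least three for $p\in Q$, and hence for every $p$ by homogeneity. So a general $G$ is invertible on its support. At such points the support map is étale, since square roots of a line bundle deform uniquely.

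The components thus correspond to the monodromy orbits of theta characteristics of smooth curves. For even $d$ the monodromy group is the full symplectic group [B1], and there are two orbits. $\square$

## 4. Extension of sections on $\mathcal N_d$

**Theorem 4.1.** *Let $r\ge9$ and $k,d\ge1$. Let $f_1,f_2\in H^0(\mathcal N_{d-1},\mathcal L)$, and assume $\iota_y^*f_1=\iota_z^*f_2$ if $d\ge2$. Then there is $f\in H^0(\mathcal N_d,\mathcal L)$ with $\iota_z^*f=f_1$ and $\iota_y^*f=f_2$.*

By duality, the first Koszul homology of $(\delta_z,\delta_y)$ on $R$ vanishes. Since $R$ is graded and bounded below, we obtain:

**Corollary 4.2.** *The pair $(\delta_z,\delta_y)$ is a regular sequence on $R$.*

For $d\le2$, semistable theta characteristics have no sections, and $N_d=|\mathcal O(d)|$. Thus $H^0(\mathcal N_d,\mathcal L)=\mathrm{Sym}^kS_d^*$. The theorem then says that polynomials on two linear subspaces which agree on the intersection have a common extension, which is clear.

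From now on $d\ge3$. Let $Y\subset N_d$ be the union of the images of $\iota_z$ and $\iota_y$. For a monomial $m$ of degree $d$, let $[m]$ be the divisor where the coefficient of $m$ in the equation of the support vanishes. Put
$$\Delta=[x^d]+[y^d]+[z^d]+\frac12\sum_{j=1}^{d-1}\big([x^{d-j}y^j]+[x^{d-j}z^j]\big).$$
Its class is $(d+2)h$. The theorem will follow from two lemmas.

**Lemma 4.3.** *The pair $(N_d,\Delta)$ is log canonical (lc), and every component of $Y$ is an lc centre.*

**Lemma 4.4.** *A section $f$ as in Theorem 4.1 exists locally on $N_d$.*

### 4.1 The boundary $\Delta$

**Proof of Lemma 4.3.** *Step 1: one symmetric matrix.* Let $(a_{ij})$ be the generic symmetric matrix of size $d$. Let $p_{ij}$ be its principal minor on the interval $[i,j]$, empty minors being $1$. We claim that
$$\Gamma=\operatorname{div}p_{1d}+\tfrac12\sum_{j<d}\operatorname{div}p_{1j}+\tfrac12\sum_{i>1}\operatorname{div}p_{id}$$
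is lc. We use the partial correlation coordinates of statistics, whose Jacobian appears in [J].

For $i<j$, let $q_{ij}$ be the minor with rows $[i,j-1]$ and columns $[i+1,j]$. Put $\rho_{ij}=q_{ij}/\sqrt{p_{i,j-1}p_{i+1,j}}$. The Desnanot–Jacobi identity $p_{ij}p_{i+1,j-1}=p_{i,j-1}p_{i+1,j}-q_{ij}^2$ gives
$$\frac1{1-\rho_{ij}^2}\,\frac{\partial\rho_{ij}}{\partial a_{ij}}=\pm\frac{\sqrt{p_{i,j-1}p_{i+1,j}}}{p_{ij}}.$$
The Jacobian matrix is triangular when the variables are ordered by $j-i$. Hence, up to a nonzero constant,
$$\bigwedge_i d\log a_{ii}\wedge\bigwedge_{i<j}d\log\frac{1+\rho_{ij}}{1-\rho_{ij}}=\frac{\bigwedge_{i\le j} da_{ij}}{p_{1d}\prod_{j<d}p_{1j}^{1/2}\prod_{i>1}p_{id}^{1/2}}.$$
The left side has at most simple poles on every model of the finite cover where the square roots are defined. Under a finite cover, log discrepancies are multiplied by ramification indices. This proves the claim.

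*Step 2: nets.* Define $\Delta$ on $\mathfrak B_d$ by the coefficients of $\det B$. Apply the congruence by $\operatorname{diag}(t,t^2,\dots,t^d)$ to $B_2$, and the congruence by $\operatorname{diag}(t^d,\dots,t)$ to $B_3$. As $t\to0$, the rescaled coefficients of $x^{d-j}y^j$ and $x^{d-j}z^j$ tend to
$$p_{1j}(B_2)\,p_{j+1,d}(B_1)\quad\text{and}\quad p_{d-j+1,d}(B_3)\,p_{1,d-j}(B_1).$$
The limit of $\Delta$ is at most $\Gamma(B_1)+\Gamma(B_2)+\Gamma(B_3)$, so it is lc. By semicontinuity of the lc threshold, $(\mathfrak B_d,\Delta)$ is lc at the origin. By homogeneity it is lc everywhere. Lemma 3.3 now shows that $(\Omega,\Delta)$ is lc.

*Step 3: the quotient.* Work locally on $N_d$ and fix $0<s<1$. A generator of a Cartier multiple of $K_{N_d}$ and the equations of $s\Delta$ define a measure on the stable locus. The pair $(N_d,s\Delta)$ is klt if and only if this measure is locally finite on $N_d$. By Proposition 3.1(ii), its product with Haar measure is the analogous measure for $(\Omega,s\Delta)$, which is locally finite.

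By Kempf–Ness theory [N], a compact subset of $N_d$ is the image of a compact subset of $\Omega$. Enlarge the latter by a compact neighbourhood of the identity in the group, and apply Fubini's theorem. It follows that $(N_d,s\Delta)$ is klt for all $s<1$, so $(N_d,\Delta)$ is lc.

*Step 4: the centres.* By symmetry, it suffices to consider a general point $G'\oplus\kappa_z$, with $G'$ a line bundle on a smooth curve of degree $d-1$. Near this point $N_d$ is the quotient of the smooth versal deformation space by the involution $(1,-1)$. There are $d-1=\dim\mathrm{Ext}^1(G',\kappa_z)$ anti-invariant coordinates $\xi_i$, so the quotient map is étale in codimension one. The image of $\iota_z$ is given by $\xi_i=u_1=u_2=0$, where $u_1,u_2$ are invariant coordinates which move the line.

The coefficients of the monomials in $x,y$ are invariant and vanish on this locus. Hence they lie in $(u_1,u_2,\xi_i\xi_j)$. Their total weight in $\Delta$ is $(d+3)/2$. The blow-up with weight $1$ on the $\xi_i$ and weight $2$ on the $u_i$ thus has log discrepancy at most $(d-1)+4-(d+3)=0$. $\square$

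Fix a connected component $N$ of $N_d$. If $-1$ acts nontrivially on $\mathcal L$ over $N$, all the sections concerned vanish and there is nothing to prove. Otherwise $\mathcal L$ descends to the stable locus. It then defines a Weil divisor $L$ on $N$, with $2L$ Cartier. By Proposition 3.1(ii), $\mathcal O_N(L)$ is the direct image of $\mathcal L$.

**Proof of Lemma 4.4.** Let $U\subset N$ be an affine open set on which $2L$ is trivial. The double cover $\hat U=\operatorname{Spec}(\mathcal O_U\oplus\mathcal O_U(L))$ is étale in codimension one. So $(\hat U,\Delta)$ is lc, and the reduced inverse image $\hat Y$ of $Y$ is a union of lc centres. Such a union is Du Bois [KK, Thm. 1.4], hence seminormal.

Define $\hat U_z$ and $\hat U_y$ in the same way over $\iota_z^{-1}U$ and $\iota_y^{-1}U$, using the direct image of $\mathcal L$. Then $f_1,f_2$ are odd functions on these covers, and $\hat U_z\sqcup\hat U_y\to\hat Y$ is finite and surjective.

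A polystable $G$ has two preimages in the cover if $\mathrm{Aut}(G)$ acts trivially on the fibre of $\mathcal L$, and one otherwise. Adding $\kappa_\lambda$ does not change this, because the automorphisms of $\kappa_\lambda^{\oplus a}$ act trivially. By uniqueness of the stable summands, $\hat U_z$ and $\hat U_y$ each inject into $\hat Y$, and their common points come from $\mathcal N_{d-2}$.

The function $(f_1,f_2)$ is therefore constant on fibres. By seminormality it descends to $\hat Y$. Extend it to $\hat U$ and take the odd part. $\square$

### 4.2 Proof of Theorem 4.1

We use the following vanishing theorem of Ambro and Fujino [F, Thm. 6.3].

*Let $\mu:N'\to N$ be a morphism of projective varieties, with $N'$ smooth. Let $\Phi$ be a $\mathbb Q$-divisor on $N'$ with simple normal crossing support and coefficients in $[0,1]$. If $L'$ is Cartier and $L'-K_{N'}-\Phi\sim_{\mathbb Q}\mu^*A$ with $A$ ample, then $H^1(N,\mu_*\mathcal O(L'))=0$.*

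We argue by descending induction on $k$. As in Siu's proof of the invariance of plurigenera [Si], the sections already extended define the ideal used at the next step. For rational $0\le c<1$ put
$$A=L-K_N-\Delta-c(L+h)\sim_{\mathbb Q}(r-8-cr)\mathcal P+\Big(k+\frac{d-1}2-c(k+1)\Big)h.$$

If $k\gg0$, take $c=0$. Then $A$ is ample, by Lemma 3.2 and because $r>8$. Choose local extensions $g_i$ of $(f_1,f_2)$ by Lemma 4.4.

For the inductive step, let $\tau_i$ be a basis of $S_d^*$, viewed as sections of $\mathcal O(1)$. The theorem for $k+1$ gives global extensions $F_i$ of $\tau_i\cdot(f_1,f_2)$. Put $g_i=F_i/\tau_i$ on $\{\tau_i\ne0\}$. Let $\Lambda$ be the span of the $F_i$ on $N$. If $\Lambda=0$, take $f=0$. Otherwise choose $c>0$ slightly smaller than $(r-8)/r$. The coefficient of $h$ in $A$ is at least $(1-c)(k+1)$, while that of $\mathcal P$ is positive and arbitrarily small. So $A$ is again ample.

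Take a log resolution $\mu:N'\to N$ and write $K_{N'}+\Delta'=\mu^*(K_N+\Delta)$. In the inductive step, arrange that the pull-back of a general divisor of $\Lambda$ is $\Psi+M$, where $\Psi\ge0$ is a fixed $\mathbb Q$-divisor and $M$ moves in a free linear system. If $c=0$, put $\Psi=M=0$. We may assume that these divisors and the exceptional divisors together have simple normal crossings. We may also assume that each component of $Y\cap N$ is the image of a divisor of log discrepancy zero.

For a prime divisor $v$ of $N'$, let $a_v\ge0$ be its log discrepancy and $b_v$ its coefficient in $\Psi$. For a local section $g$ of $\mathcal O_N(L)$, let $v(g)$ be the coefficient of $v$ in $\mu^*\operatorname{div}g$. Call $v$ *special* if $a_v=b_v=0$ and $\mu(v)\not\subset Y$. Define $\mathcal J\subset\mathcal O_N(L)$ by the conditions
$$v(g)+a_v>c\,b_v\quad\text{for all non-special }v.$$

The sheaf $\mathcal J$ has three properties.

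(a) *Its sections pull back to zero under $\iota_z$ and $\iota_y$.* Indeed $v(g)>0$ for a divisor $v$ dominating any given component of $Y$, and $\mathcal N_{d-1}$ is reduced.

(b) *It contains the differences $g=g_i-g_j$.* We have $v(g)\ge b_v$, which suffices if $b_v>0$ or $a_v>0$. For the remaining non-special $v$ we have $\mu(v)\subset Y$, and $g$ vanishes along $Y$.

(c) *$H^1(N,\mathcal J)=0$.* Put $\Xi=\mu^*L-\Delta'-c\Psi$. Let $L'$ be the integral divisor equal to $\lceil\Xi\rceil$ along the non-special divisors and to $\lfloor\Xi\rfloor+1$ along the special ones. Then $\mathcal J=\mu_*\mathcal O(L')$. The divisor $\Phi=L'-\Xi+cM$ has simple normal crossing support and coefficients in $[0,1]$, and $L'-K_{N'}-\Phi\sim_{\mathbb Q}\mu^*A$. The vanishing theorem applies.

By (b) and (c), the $g_i$ can be corrected by sections of $\mathcal J$ so that they glue. By (a), the resulting section extends $(f_1,f_2)$. $\square$

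## 5. Injectivity of the morphism $\mathrm{SD}_d$

**Proposition 5.1.** *The map $\mathrm{SD}$ is injective. For every $s\in H^0(\mathcal M,\mathcal D^d)$, the section $\delta_z^es$ lies in its image for $e\gg0$.*

We compare both sides with invariants of matrices, as Yuan [Y] does for the linear groups. If $r$ is odd, $\mathcal L$ has no sections on the odd components of $\mathcal N_d$. Accordingly, the index $j$ below takes the values $0$ and $r$ when $r$ is even. When $r$ is odd it takes only the value $0$, and the odd case is to be ignored.

### 5.1 Functions on $\mathcal M_\ell$

Identify self-adjoint endomorphisms of $H$ with $\Lambda^2H$. Then $C=[X,Y]$ lies in $\mathrm{Sym}^2H$. Let $\mathsf U^j$ be the space of $Sp(H)$-invariant polynomials in $(X,Y,\alpha)$ which are linear in $\alpha\in\Lambda^jH$. Let $\mathsf J^0\subset\mathsf U^0$ consist of the invariants in the ideal of $(r+1)$-minors of $C$. Let $\mathsf J^r\subset\mathsf U^r$ consist of the invariants in the module generated by the coordinates of $\alpha\wedge C\in\Lambda^{r+1}H\otimes H$. Substituting $\alpha=1$ for $j=0$ and $\alpha=\Lambda^rI$ for $j=r$ gives
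$$H^0(\mathcal M_\ell,\mathcal O)=\bigoplus_j\mathsf U^j/\mathsf J^j.\tag{3}$$

This follows from §2.2 and the fundamental theorems for $SO(r)$ [W, §§II.9, II.17]. These say that the invariants of $I$ are generated by $C=-II^*$ and $\alpha=\Lambda^rI$, with the relations $\Lambda^{r+1}C=0$, $\alpha\wedge C=0$ and $\alpha\otimes\alpha=\pm\Lambda^rC$. For odd $r$, the element $-1\in Sp(H)$ eliminates the part that is odd in $\alpha$.

One must check that the only relations among the terms linear in $\alpha$ come from $\alpha\wedge C=0$. Let $\pi$ be a wedge of $s$ columns of $C$. Modulo $\alpha\wedge C$, the tensor $\alpha\otimes\pi\in\Lambda(H\otimes\mathbb C^2)$ is killed by the raising operator of $\mathfrak{sl}_2$, and it has weight $r-s$. So it is zero for $s=r+1$, and equal to $\pi\otimes\alpha$ for $s=r$. These identities make the product defined by $\alpha\otimes\alpha=\pm\Lambda^rC$ well defined and associative, as required.

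### 5.2 A reciprocity law

Let $W=\mathbb C^m$. For $A\in(\Lambda^2H)^3$ and $B\in\mathfrak B_m=(\mathrm{Sym}^2W)^3$, put $A\cdot B=\sum A_i\otimes B_i\in\Lambda^2(H\otimes W)$. For $u\in W$, define
$$\Theta(A,\alpha;B,u)=\big[(\alpha\otimes u^j)\wedge\exp(A\cdot B)\big]_{\rm top}.$$
Let $\mathsf U_m^j$ be the space of polynomials in $(A,\alpha)$, linear in $\alpha$, which transform by $\det^m$ under $GL(H)$. Let $\mathsf V_m^j$ be the space of polynomials in $(B,u)$, of degree $j$ in $u$, which transform by $\det^n$ under $GL(W)$. The next lemma is a Pfaffian analogue of the reciprocity of Derksen and Weyman [DW].

**Lemma 5.2.** *There is an isomorphism $\mathsf U_m^j\simeq(\mathsf V_m^j)^*$ sending $\Theta(\,\cdot\,;B,u)$ to evaluation at $(B,u)$.*

**Proof.** Write $nm=2q+j$; both spaces vanish if $q<0$. Let $\Sigma$ be the $SL(H)$-coinvariants of $H^{\otimes nm}$, and $\Sigma'$ the $SL(W)$-coinvariants of $W^{\otimes nm}$. By Schur–Weyl duality they are irreducible $\mathfrak S_{nm}$-modules. The determinant of $H\otimes W$ is a nonzero pairing between them with values in the sign representation, so it is perfect. Tensor it with the standard pairing on $(\mathbb C^3)^{\otimes q}$.

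Consider the subgroup $(\mathfrak S_2\wr\mathfrak S_q)\times\mathfrak S_j$. The images of the tensors $A^{\otimes q}\otimes\alpha$ span the part of $\Sigma\otimes(\mathbb C^3)^{\otimes q}$ on which it acts by the sign of $\mathfrak S_{nm}$. This part is $(\mathsf U_m^j)^*$. The images of the $B^{\otimes q}\otimes u^{\otimes j}$ span the invariant part of $\Sigma'\otimes(\mathbb C^3)^{\otimes q}$, which is $(\mathsf V_m^j)^*$. The pairing between these two parts is perfect, and it is a nonzero multiple of $\Theta$. $\square$

Setting $A=(X,Y,1)$ embeds $\mathsf U_m^j$ in $\mathsf U^j$. Multiplication by the Pfaffian of $A_3$ shows that these subspaces increase with $m$. Their union is $\mathsf U^j$, because an $Sp(H)$-invariant extends equivariantly to the open set where $A_3$ is nondegenerate.

### 5.3 Symmetric presentations

Put $\mathfrak P_d^0=\mathfrak B_d$. Let $\mathfrak P_d^r$ be the space of symmetric maps $\varphi:F^*(-3)\to F$, where $F=\mathcal O\oplus\mathcal O(-1)^{d-3}$. If $\det\varphi\ne0$, the cokernel is a theta characteristic, with $h^0=0$ in the first case and $h^0=1$ in the second. Every theta characteristic with $h^0\le1$ on a smooth curve arises in this way [B2, Prop. 4.2].

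**Lemma 5.3.** *Outside a subset of codimension at least two in $\mathfrak P_d^j$, the cokernel is a semistable theta characteristic.*

**Proof.** The values of $\varphi$ at two distinct points are independent. So the condition $\det\varphi=0$ has codimension at least two. This settles $j=0$, since a sheaf without sections has no subsheaf with $\chi>0$.

For $j=r$, a destabilizing subsheaf has degree less than $d$ and contains the unique section. The matrix $\varphi$ with its first row deleted then drops rank along a curve, hence at a point of $\ell$ and at a point of $\ell'$. Dropping rank at a given point has codimension two. So this locus has codimension at least $\min(2,4-2)=2$. $\square$

On this open set $\mathcal L$ is trivial, and its trivialization is unique up to a constant. A section $f\in H^0(\mathcal N_d,\mathcal L)$ thus gives a polynomial $f^\flat$ on $\mathfrak P^j_d$. Its character is determined by that of $\mathcal L^2=\det R\Gamma(G)^{-r}\otimes\mathcal O(n)$. For an automorphism $g$ of the target of $\varphi$, one finds
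$$f^\flat(g\varphi g^t)=g_{11}^{-j}(\det g)^nf^\flat(\varphi).\tag{4}$$

For $j=0$ this says that $f^\flat\in\mathsf V_d^0$. For $j=r$, put $m=d-2\ge2$ and $Z=\operatorname{diag}(z,1,\dots,1)$. By (4), the function $(B,e_1)\mapsto f^\flat(ZBZ)$ extends equivariantly to all $(B,u)$ with $u\neq0$. It then extends across $u=0$ and gives an element of $\mathsf V_m^r$. Transposing and using Lemma 5.2, we obtain maps
$$\pi_m^0:\mathsf U_m^0\to R_m,\qquad\pi_m^r:\mathsf U_m^r\to R_{m+2}.$$
Up to nonzero constants, they satisfy
$$\pi_{m+1}^j(g)=\delta_z\pi_m^j(g),\qquad \mathrm{SD}(\pi_m^jg)|_{\mathcal M_\ell}=g\bmod\mathsf J^j,\tag{5}$$
where $\mathcal D$ is trivialized by $\delta_z$.

It suffices to check (5) for $g=\Theta(\,\cdot\,;B,e_1)$. The first formula corresponds to adding the block $(z)$ to $B$. For the second we use §2.2. For $j=0$, the complex $R\Gamma(E\otimes\operatorname{cone}B)$ is given by the matrix $A\cdot B$. For $j=r$, the complex $R\Gamma(E\otimes\operatorname{cone}ZBZ)$ is given by
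$$\begin{pmatrix}0&-(I\otimes e_1)^t\\ I\otimes e_1&A\cdot B\end{pmatrix}.$$
The Pfaffian of this matrix is a constant multiple of $\Theta$. Its determinant is a constant multiple of $(\theta_d^\flat)^2$, by Lemma 5.3 and because units on $M^{\rm fr}$ are constant. This proves (5).

Proposition 5.1 results from the following two lemmas.

**Lemma 5.4.** *For $\xi\in R_d$ and $e\gg0$, the element $\delta_z^e\xi$ lies in the sum of the images of the maps $\pi^j_m$.*

**Lemma 5.5.** *If $g\in\mathsf J^j$, then $\pi_m^j(g)=0$ for $m\gg0$.*

Indeed, suppose $\mathrm{SD}(\xi)=0$, and write $\delta_z^e\xi=\sum_j\pi^j(g_j)$. By (3) and (5), each $g_j$ lies in $\mathsf J^j$. By Lemma 5.5, a power of $\delta_z$ kills $\xi$. Corollary 4.2 gives $\xi=0$. The second assertion of the proposition follows from (3) and (5), since $\mathcal M_\ell$ is dense.

**Proof of Lemma 5.4.** We may assume that $d\ge4$ is even. By Corollary 3.4, $R_d$ is then spanned by evaluations at points of the spaces $\mathfrak P_d^j$. For $j=0$ these lie in the image of $\pi_d^0$.

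For $j=r$ we use a symmetric form of Higman's linearization trick. Let $a=\lambda e_1$, with $\lambda$ a linear form. Let $b$ be a column whose first entry is quadratic and whose other entries are linear. For every $f\in H^0(\mathcal N_{d+2},\mathcal L)$,
$$f^\flat\begin{pmatrix}\varphi&za&b\\za^t&0&-z\\b^t&-z&0\end{pmatrix}=f^\flat\begin{pmatrix}\varphi+ab^t+ba^t&0&0\\0&0&-z\\0&-z&0\end{pmatrix}.\tag{6}$$
To see this, add $\lambda$ times the last row to the first, and do the same for the columns. Then scale the last two indices by $t^{-1}$ and $t$, and let $t\to0$. By (4), these operations do not change $f^\flat$.

The last block on the right presents $\kappa_z^{\oplus2}$. Read (6) from right to left. With $b$ a multiple of $e_1$, we remove one by one the monomials of the cubic entry. With $b=\lambda'e_i$, $i>1$, we then remove the monomials of the first row which are not divisible by $z$. We arrive at a matrix of the form $ZBZ$, and evaluation there lies in the image of $\pi^r_m$ for the corresponding $m$. $\square$

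**Proof of Lemma 5.5.** *Generators of $\mathsf J^j$.* Put $\tilde C=C\otimes(e_1\wedge e_2)\in\Lambda^2(H\otimes\mathbb C^2)$. Up to constants, the coordinates of $\tilde C^{r+1}$ are the $(r+1)$-minors of $C$, and those of $(\alpha\otimes e_1^r)\wedge\tilde C$ are the coordinates of $\alpha\wedge C$.

Let $w$ be a $2\times2$ matrix over the free algebra $\mathbb C\langle x,y\rangle$, self-adjoint for the involution $*$ which transposes matrices and reverses words. It gives a covariant $w(X,Y)\in\Lambda^2(H\otimes\mathbb C^2)$. By the first fundamental theorem for $Sp(H)$ [P], the covariants with values in $\Lambda^{2i}(H\otimes\mathbb C^2)$ are generated over $\mathsf U^0$ by products of such $w$. By polarization, $\mathsf J^0$ and $\mathsf J^r$ are spanned respectively by the elements
$$g\,\langle\tilde C^{r+1},w^{r+1}\rangle\qquad\text{and}\qquad g\,\langle(\alpha\otimes e_1^r)\wedge\tilde C,\,w^{r/2+1}\rangle,\tag{7}$$
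with $g\in\mathsf U^0$. By Lemma 5.2 we may take $g=\Theta(\,\cdot\,;B')$ for a net $B'$ with $\det B'\ne0$.

*A one-parameter family.* Consider the self-adjoint $4\times4$ matrix
$$\psi_s=\begin{pmatrix}s(xy-yx)J&1\\1&w\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
The definition of $\Theta$ makes sense with $\psi_s(X,Y)$ in place of $A\cdot B$, and gives
$$\Theta(\,\cdot\,;\psi_s,e_1)=\sum_ic_is^i\,\langle(\alpha\otimes e_1^j)\wedge\tilde C^i,\,w^{i+j/2}\rangle,\qquad c_i\ne0.$$
For columns $a,b$ over the free algebra, the matrices
$$\psi+ab^*+ba^*\qquad\text{and}\qquad\begin{pmatrix}\psi&a&b\\a^*&0&-1\\b^*&-1&0\end{pmatrix}$$
have the same $\Theta$ up to sign. They also have the same determinant, up to sign, at every pair of matrices.

Use this operation to remove all words of length at least two from $w$. Then remove the commutator, using $(a,b)=(xe_1,sye_2)$ and $(ye_1,-sxe_2)$. Homogenize with $z$ and add the block $B'$. We obtain a net $B_s$, of size $m$ say. Up to constants, the elements (7) are the coefficients of $s^{r+1}$ and of $s$, respectively, in $\Theta(\,\cdot\,;B_s,e_1)$.

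*The case $j=r$.* Apply (6) to the last two borderings of $ZB_sZ$. Their contributions cancel, because $x$ and $y$ now commute. So $f^\flat(ZB_sZ)$ is independent of $s$ for every $f$. Hence $\pi_m^r$ kills the coefficient of $s$.

*The case $j=0$.* We must show that $f^\flat(B_s)$ has degree at most $r$ in $s$. The form $\det B_s$ is nonzero and independent of $s$. Since $N_m$ is a projective good quotient, the family $\operatorname{coker}B_s$ has a semistable limit $G_\infty$ at $s=\infty$, after a finite base change. Normalize the valuation there by $v(s)=-1$, and put $\varepsilon=v(\mathrm{pf})$. The constant equation $\det B_s$ trivializes $\mathcal O(1)$ along the completed family. Therefore $f^\flat(B_s)$ is a constant multiple of $f/\mathrm{pf}^{\,r}$, and
$$\deg_sf^\flat(B_s)\le r\varepsilon.$$

By Lemma 3.2, choose $F$ of rank $\rho$, trivial on $\ell$, with $H^*(F\otimes G_\infty)=0$. The canonical section $\sigma_F$ of the bundle (1) does not vanish at $G_\infty$. On nets, $\sigma_F/\mathrm{pf}^{\,2\rho}$ is a constant multiple of $\det B(X_F,Y_F,1)$. Hence
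$$2\rho\varepsilon=\deg_s\det\psi_s(X_F,Y_F)\le\operatorname{rank}([X_F,Y_F]\otimes J)\le2\rho.$$
Thus $\varepsilon\le1$, as required. $\square$

## 6. Proof of Theorem 1.1

It remains to prove surjectivity. Let $s\in H^0(\mathcal M,\mathcal D^d)$. The image of $\mathrm{SD}$ is spanned by the sections $\theta(\,\cdot\,,G)$, so it does not depend on the choice of coordinates. Apply Proposition 5.1 to $\ell$ and to $\ell'$. For large $e$ we find $\xi,\xi'\in R_{d+e}$ with
$$\delta_z^es=\mathrm{SD}(\xi),\qquad\delta_y^es=\mathrm{SD}(\xi').$$
By injectivity, $\delta_y^e\xi=\delta_z^e\xi'$. By Corollary 4.2, the pair $(\delta_z^e,\delta_y^e)$ is a regular sequence on $R$. Hence $\xi=\delta_z^e\eta$ for some $\eta\in R_d$. Since $\mathcal M$ is integral, $s=\mathrm{SD}_d(\eta)$.

The last assertion of the theorem follows from Corollary 3.4. $\square$

## 7. Sections of $\mathcal D^d$ for $d\le3$

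**Proof of Proposition 1.2.** By Theorem 1.1 it suffices to compute $H^0(\mathcal N_d,\mathcal L)$. For $d\le2$ this was done at the beginning of Section 4.

Let $d=3$. A semistable theta characteristic with a nonzero section is the structure sheaf of a cubic. On this component, (4) shows that the sections of $\mathcal L$ are the polynomials of degree $k-r/2$ on $S_3$. This gives the last summand.

The other component is the quotient by $GL(3)$ of the open set $\det B\ne0$ in $\mathfrak B_3$. Let $N$ be its moduli space. Here $\mathcal P$ is trivial, so $h$ is ample, and the support map $p:N\to\mathbb P_9$ is finite of degree three. The group acts on $\det\mathfrak B_3$ by $\det^{12}$, so $\omega_N=\mathcal O(-6)$.

By Boutot's theorem [Bo], $N$ has rational singularities. Thus $p_*\mathcal O_N$ is locally free. By Kodaira vanishing and Serre duality, no twist of it has intermediate cohomology. Horrocks' criterion gives
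$$p_*\mathcal O_N=\mathcal O\oplus\mathcal O(-a)\oplus\mathcal O(-b),\qquad0<a\le b.$$
Duality for $p$ gives $(p_*\mathcal O_N)^*\simeq(p_*\mathcal O_N)(4)$, whence $a=2$ and $b=4$. The three module generators have distinct degrees, so they can be chosen $SL(3)$-invariant. This gives the first three summands. $\square$
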